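# Large solutions of the Maxwell–Dirac system: spherically symmetric global regularity in dimension three, and blow-up in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Maxwell–Dirac system without smallness assumptions. In the physical, charge-critical dimension three, we prove that all regular spherically symmetric data have global regular solutions, for any charge, any mass and any number of Dirac fields. In every dimension $d\ge5$, and in the energy-critical dimension four with two Dirac fields, we construct smooth finite-energy data that blow up in finite time.

## 1. Introduction

Let $\alpha_1,\dots,\alpha_d,\beta$ be anticommuting Hermitian $N\times N$ matrices with square $I$, and let $m\ge0$. The Maxwell–Dirac system on $\mathbb R^{1+d}$ is

$$
\begin{gathered}
(\partial_t+iV)\psi+\alpha\cdot(\nabla-iA)\psi+im\beta\psi=0,\\
\operatorname{div}E=|\psi|^2,\qquad \partial_tE_j-\partial_kF_{jk}=-\psi^*\alpha_j\psi,
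\end{gathered}\tag{MD}
$$

where $E=-\nabla V-\partial_tA$ and $F_{jk}=\partial_jA_k-\partial_kA_j$. The least possible $N$ is $2^{\lfloor (d+1)/2\rfloor}$. Larger $N$ describes several Dirac fields coupled to one electromagnetic field.

The system is invariant under

$$
(\psi,V,A)\mapsto(\lambda^{3/2}\psi,\lambda V,\lambda A)(\lambda t,\lambda x),\qquad m\mapsto\lambda m. \tag{1.1}
$$

The conserved charge $\int|\psi|^2$ is critical for $d=3$. The conserved energy is critical for $d=4$, but it has no sign. The basic question is whether large smooth solutions stay smooth.

### Known results

For $d=1,2$, large solutions are global, by Chadam [Ch] and D'Ancona–Selberg [DS].

For $d=3$, D'Ancona–Foschi–Selberg [DFS] proved almost optimal local well-posedness. Global existence is known for small, decaying data [CC, Ge, FST]. Herr–Ifrim–Spitz [HIS] proved this under mild hypotheses, together with precise modified scattering; see also [CL]. There are also standing waves [EGS]. Large-data results for related three-dimensional Dirac models with indefinite energy are conditional or concern special regimes, such as the nonrelativistic limit [CHL, CHN].

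For $d\ge4$ and $m=0$, Gavrus–Oh [GO] proved global well-posedness for small critical data and left the large-data case open. The scalar counterpart, Maxwell–Klein–Gordon, is globally well-posed for all finite-energy data when $d=4$ [OT, KL].

To my knowledge, no finite-time singularity of (MD) from smooth data was known in any dimension, and the three-dimensional large-data problem was open even in spherical symmetry.

### New results

For $d=3$ write $\mathbb C^N=\mathbb C^4\otimes\mathbb C^n$. Let $S$ be the spin representation of $SU(2)$ on $\mathbb C^4$, and let $U$ be any unitary representation on $\mathbb C^n$. Data are *spherically symmetric* if $E$ and $F$ are rotation invariant and

$$\psi(gx)=(S(g)\otimes U(g))\psi(x),\qquad g\in SU(2).$$

The first nontrivial case, $n=2$, is a pair of electrons in a spin singlet, as in [FSY]. General $U$ allows any finite number of filled angular momentum shells.

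A regular radial divergence-free vector field vanishes. So symmetric solutions have $F=0$, and in the gauge $A=0$ they satisfy

$$
\partial_t\psi+\alpha\cdot\nabla\psi+im\beta\psi+iV\psi=0,\qquad V=\frac1{4\pi|x|}*|\psi|^2. \tag{1.2}
$$

Conversely, a symmetric solution of (1.2) solves (MD), because $\partial_tE+\psi^*\alpha\psi$ is radial and divergence free.

**Theorem 1.** *Let $d=3$, $m\ge0$, let $k\ge3$ be an integer, and let $n$ and $U$ be arbitrary. Every spherically symmetric $\psi_0\in H^k(\mathbb R^3)$ generates a unique global solution $\psi\in C(\mathbb R;H^k)$ of (1.2), and hence a global solution of (MD).*

*If $m=0$ and $\psi_0\in C_c^\infty$, then moreover*
$$|\psi(t,x)|\le C\,(1+|t|+|x|)^{-1}\bigl(1+\bigl||t|-|x|\bigr|\bigr)^{-2}.$$

This is not a defocusing phenomenon. Replacing the Dirac operator in (1.2) by its negative branch $-\sqrt{m^2-\Delta}$ gives the gravitational Hartree system, in which large symmetric data do collapse [FL].

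**Theorem 2.** *Let $m\ge0$, and suppose that either $d\ge5$, or $d=4$ and $N\ge8$. There are $T>0$ and data at time $-T$ with $\psi,A\in C_c^\infty(\mathbb R^d)$, $E\in H^\infty(\mathbb R^d)$ and $\operatorname{div}E=|\psi|^2$, for which the following holds. The solution is smooth in the cone $\{|x|\le|t|,\ -T\le t<0\}$, and in a suitable gauge*
$$|t|^{3/2}\psi(t,|t|y)\to\Psi(y)\quad\text{uniformly for }|y|\le1\text{ as }t\uparrow0,$$
*where $\Psi$ is smooth and $\Psi(0)\ne0$. In particular, these data have no global smooth solution.*

*For large $k$, the same asymptotics hold on a Lipschitz submanifold of finite codimension in the space of all $H^k$ data on $\{|x|\le T\}$ satisfying the constraints.*

For $d=4$ and $m=0$ the solution we construct has radial density, current and electric field, and no magnetic field. In this sense the dimension in Theorem 1 is sharp.

Two cases are not settled here. One is $d=3$ without symmetry, which includes the case of a single Dirac field. The other is $d=4$ with $N=4$.

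### Methods

Theorem 1 uses no conserved energy. The charge flux shows that rescaled limits at a singularity do not radiate. Suitably chosen limits are then static. A nontrivial static limit must surround a point charge, which leads to an infinite descent in the charge. The scheme is inspired by work on symmetric wave maps [CT, St] and by the rigidity of nonradiating waves [DKM].

Theorem 2 rests on a self-similar solution. We find it by shooting from the light cone, using a first integral and a winding number. For shooting methods in wave maps, see [Bi].

## 2. Preliminaries

Any smooth $V$ can be prescribed by a gauge transformation that is trivial at the initial time. With $V$ prescribed, $Z=(\psi,A,F,E)$ solves

$$
\begin{aligned}
\partial_t\psi+\alpha\cdot\nabla\psi&=i(\alpha\cdot A-V-m\beta)\psi,& \partial_tA&=-E-\nabla V,\\
\partial_tF_{jk}+\partial_jE_k-\partial_kE_j&=0,& \partial_tE_j-\partial_kF_{jk}&=-\psi^*\alpha_j\psi .
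\end{aligned}\tag{2.1}
$$

This is a semilinear symmetric hyperbolic system with propagation speed one. It preserves the constraints $F=dA$ and $\operatorname{div}E=|\psi|^2$. In particular, smooth solutions of (MD) are unique up to gauge in backward light cones.

**Lemma 2.1.** *Let $K$ be a Hermitian matrix whose eigenvalues have modulus at least $\kappa>0$. Suppose $y'=(K+o(1))y$ as $s\to\infty$, and $|y|\le Ce^{\sigma s}$ with $\sigma<\kappa$. Then $|y|\le C_\epsilon e^{-(\kappa-\epsilon)s}$ for every $\epsilon>0$.*

*Proof.* Let $y_\pm$ be the components in the positive and negative spectral subspaces of $K$, and put $g=|y_+|^2-|y_-|^2$. For small $\epsilon$ and large $s$,
$$g'\ge2(\kappa-\epsilon)|y|^2\ge2(\kappa-\epsilon)|g|.$$
The growth bound forces $g\le0$ there. Hence $\int_s^\infty|y|^2\le C|g(s)|\le Ce^{-2(\kappa-\epsilon)s}$. The claim follows since $|y'|\le C|y|$. ∎

## 3. Proof of Theorem 1

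Hardy's inequality, the Leibniz rule and interpolation give $\|V\psi\|_{H^k}\le C\|\psi\|_{H^1}^2\|\psi\|_{H^k}$, and show that the nonlinearity is locally Lipschitz on $H^k$. So (1.2) is locally well-posed, preserves the symmetry, and can be continued as long as the $H^1$ norm stays bounded.

By time reversal and translation, it suffices to consider a solution on $[-T,0)$ and bound its $H^1$ norm as $t\uparrow0$. Constants may depend on $T$, $m$, $U$ and the data.

### 3.1. Radial equations and charge flux

The equivariant maps $S^2\to\mathbb C^N$ form a finite-dimensional space. We give it the $L^2$ norm $|\cdot|$ of the normalized surface measure. The function $w(t,r)=r\psi(t,r\,\cdot)$ takes values in this space.

We use the standard polar form of the Dirac operator [Th, §4.6]:
$$\alpha\cdot\nabla=\alpha_r\Bigl(\partial_r+\frac1r-\frac Kr\Bigr),\qquad \alpha_r=\alpha\cdot\frac x{|x|}.$$
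Here the spin-orbit operator $K$ is self-adjoint, commutes with rotations, anticommutes with $\alpha_r$, and has nonzero integer eigenvalues. The operator $\Gamma=\alpha_rK$ is skew-adjoint.

Define the outgoing part, the incoming part and the enclosed charge by
$$u=\tfrac12(1+\alpha_r)w,\qquad v=\tfrac12(1-\alpha_r)w,\qquad q(t,r)=\int_0^r|w(t,s)|^2\,ds.$$
Then $0\le q\le Q:=\|\psi\|_{L^2}^2/4\pi$. With $D_\pm=\partial_t\pm\partial_r+iV$ and $M=\Gamma/r-im\beta$, we have

$$D_+u=Mv,\qquad D_-v=Mu,\qquad V=\int_r^\infty \frac{q(t,s)}{s^2}\,ds, \tag{3.1}$$

$$(\partial_t+\partial_r)q=2|v|^2,\qquad(\partial_t-\partial_r)q=-2|u|^2. \tag{3.2}$$

We call the lines $t-r=\text{const}$ outgoing rays, and the lines $t+r=\text{const}$ incoming rays. When (3.1) is integrated along rays, $V$ contributes only a phase. Also $\|M\|\le C/r$ for $r\le3T$.

By (3.2), $q(-s,s)$ decreases to a limit $q_*\ge0$ as $s\downarrow0$, and $h(s)=|u(-s,s)|$ belongs to $L^2(0,T)$.

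Inside the cone $r<|t|$, split $u=u^\flat+u^\sharp$, where $D_+u^\flat=0$ and $u^\flat=u$ on $r=|t|$. Integrate the equation for $v$ from $t=-T$, and the equation for $u^\sharp$ from the cone. By (3.2) and Cauchy–Schwarz,

$$|v|\le Cr^{-1/2}\quad(r\le2T),\qquad |u^\sharp|\le Cr^{-1/2}\quad(r<|t|). \tag{3.3}$$

**Lemma 3.1.** *For every $L>1$, we have $q(\lambda t,\lambda r)\to q_*$ as $\lambda\to0$, uniformly for $-L\le t<0$ and $L^{-1}\le r\le L$.*

*Proof.* Use the coordinates $s=(r-t)/2$ and $b=(r+t)/2$. Fix $\theta\in(0,1)$. For small $\tau$ consider the rectangle
$$\tau\le s\le T/2,\qquad b\in I=(-\theta\tau,\tau),$$
on which $r\ge(1-\theta)s$. Put $g(s)=\|v(s,\cdot)\|_{L^2(I)}$.

Integrating the equation for $u$ from $b=0$ gives $|u(s,b)|\le h(s)+C_\theta\tau^{1/2}g(s)/s$. Integrating the equation for $v$ from $s=T/2$ then gives
$$g(s)\le C_\theta\tau^{1/2}\Bigl(1+\int_\tau^{T/2}\frac{h(s')}{s'}\,ds'\Bigr)+C_\theta\tau\int_s^{T/2}\frac{g(s')}{s'^2}\,ds'.$$
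The first term tends to zero with $\tau$, because $h\in L^2$. By Gronwall's inequality, $g(\tau)\to0$. By (3.2), the oscillation of $q$ on $\{s=\tau,\ b\in I\}$ is at most $2g(\tau)^2$. Since $\theta$ is arbitrary, the lemma follows. ∎

### 3.2. An ε-regularity lemma

**Lemma 3.2.** *Let $-T\le t-R<t<0$. Suppose $q(t',r')\le\Lambda r'^{3/4}$ for all $t'\in[t-R,t]$ and $r'>0$, where $\Lambda R^{3/4}\ge1$. Then, for $0<4r\le\rho\le R$,*
$$q(t,r)\le C\Lambda r\rho^{-1/4}(1+\Lambda\rho^{3/4})^2.$$

*Proof.* In this time slab, $0\le V\le4\Lambda r'^{-1/4}$. For $0\le s\le R$ put
$$\Sigma_s=\{r'>0:|r'-s|\le r\},\qquad S(s)=\int_{\Sigma_s}|w(t-s,r')|^2\,dr'.$$
These shells are swept out by the incoming rays $r'=s+c$, $|c|\le r$.

By (3.2), the integral of $|u|^2$ over the part of such a ray with $r'\le\ell$ is at most $\Lambda\ell^{3/4}$. Integrate $D_-v=Mu$ from time $t-R$, using (3.3) at that time and Cauchy–Schwarz on dyadic pieces. On these rays we obtain
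$$|v|\le CR^{-1/2}+C\Lambda^{1/2}r'^{-1/8}\le C\Lambda^{1/2}r'^{-1/8}.$$
Consequently

$$\int_0^\ell S(s)\,ds\le C\Lambda r\ell^{3/4}\qquad(r\le\ell\le R). \tag{3.4}$$

In particular, $S(s_0)\le C\Lambda r\rho^{-1/4}$ for some $s_0\in[\rho/2,\rho]$.

The free massless propagator $e^{-s\alpha\cdot\nabla}$ is unitary. By the strong Huygens principle, its kernel is supported on $|x|=s$. Duhamel's formula therefore gives
$$q(t,r)^{1/2}\le S(s_0)^{1/2}+\int_0^\rho\|Vw(t-s)\|_{L^2(\Sigma_s)}\,ds+m\int_0^\rho S(s)^{1/2}\,ds.$$

Consider the first integral. The range $s\le2r$ contributes at most $C\Lambda^{3/2}r^{9/8}$, because $\int_0^{3r}r'^{-1/2}|w|^2\,dr'\le C\Lambda r^{1/4}$. By (3.4), a dyadic range $s\sim\ell\ge2r$ contributes at most $C\Lambda^{3/2}r^{1/2}\ell^{5/8}$.

By (3.4) again, the mass term is at most $Cm\rho\,(\Lambda r)^{1/2}\rho^{-1/8}$, and $m\rho\le mT$. Adding these bounds proves the lemma. ∎

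Let $e(t,r)=q(t,2r)-q(t,r)$ be the charge of a dyadic annulus.

**Lemma 3.3.** *There are $\epsilon_0,C>0$ with the following property. If $-T\le t_0-R<t_0<0$ and $e\le\epsilon_0$ on $[t_0-R,t_0]\times(0,R]$, then $q(t_0,r)\le Cr/R$ for all $r>0$.*

*Proof.* Let
$$G=\max_{t_0-R\le t\le t_0,\ r>0}\ q(t,r)\Bigl(\frac{t-t_0+R}{r}\Bigr)^{3/4}.$$
The maximum is attained, say at $(t_1,r_1)$, because $q\le Q$ and $q=O(r^3)$ on compact time intervals.

Fix $L\ge4$ and suppose $G\ge\max(1,2QL^{3/4})$. Put $R_1=(t_1-t_0+R)/2$ and $\Lambda=GR_1^{-3/4}$. Then $q\le\Lambda r^{3/4}$ for $t\in[t_1-R_1,t_1]$, while
$$Q\ge q(t_1,r_1)\ge\tfrac12\Lambda r_1^{3/4}.$$
Hence $Lr_1\le R_1$. Moreover,
$$\tfrac38\Lambda r_1^{3/4}\le q(t_1,r_1)-q(t_1,r_1/16)\le4\epsilon_0.$$
Lemma 3.2 with $\rho=Lr_1$ now gives
$$\tfrac12\le CL^{-1/4}(1+11\epsilon_0L^{3/4})^2.$$
This is false if we choose first $L$ large and then $\epsilon_0$ small.

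Thus $G\le C$. Apply Lemma 3.2 once more, on $[t_0-R/2,t_0]$, with $\Lambda=CR^{-3/4}$ and $\rho=R/2$. This proves the claim for $r\le R/8$. For larger $r$ use $q\le Q$. ∎

### 3.3. Rescaled limits

Call a sequence $(t_n,\lambda_n)$ *admissible* if $t_n<0$, $t_n\to0$, $\lambda_n>0$ and $\lambda_n/|t_n|\to0$. Put
$$(q_n,w_n,V_n)(t,r)=(q,\lambda_n^{1/2}w,\lambda_nV)(t_n+\lambda_nt,\lambda_nr).$$

**Lemma 3.4.** *Along a subsequence, $q_n$ and $V_n$ converge locally uniformly on $\mathbb R\times(0,\infty)$, and $w_n$ converges in $L^2_{\rm loc}$. The limit $(q,w,V)$ solves (3.1)–(3.2) with $m=0$. It satisfies*

$$|\partial_t^jw|\le C_jr^{-1/2-j}\quad(j\ge0),\qquad|\partial_rw|\le Cr^{-3/2}, \tag{3.5}$$

*with constants independent of the sequence.*

The limit may carry a point charge, that is, $q(t,0+)$ may be positive.

*Proof. Convergence.* Every compact set eventually lies inside the rescaled cone. There $|v_n|+|u_n^\sharp|\le Cr^{-1/2}$ by (3.3). Since $h\in L^2$, we have $u_n^\flat\to0$ in $L^2$ on incoming segments, uniformly over compact sets.

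By (3.2), the $q_n$ are locally equi-Lipschitz up to errors that tend to zero. So a subsequence converges locally uniformly. Since $q_n\le Q$, the same holds for $V_n$.

By (3.1), the $u_n^\sharp$ are locally equi-Lipschitz in the outgoing direction. After a diagonal extraction they therefore converge weakly on every compact incoming segment.

Integrate the equation for $v_n$ along the incoming ray from $(t-L,r+L)$ to $(t,r)$. The integral converges as $n\to\infty$, since the phases converge uniformly. The boundary term is $O(L^{-1/2})$. Letting $L\to\infty$ shows that $v_n$ converges pointwise. The same argument on outgoing rays, with dominated convergence, shows that $u_n^\sharp$ converges pointwise. The equations and the bound $|w|\le Cr^{-1/2}$ pass to the limit.

*Derivative bounds.* Suppose the first bound in (3.5) holds up to order $j$. Since $\partial_tq=|v|^2-|u|^2$, we get $|\partial_t^lV|\le Cr^{-1-l}$ for $l\le j+1$. So $z_+=\partial_t^ju$ and $z_-=\partial_t^jv$ satisfy

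$$D_\pm z_\pm=Mz_\mp+f_\pm,\qquad|f_\pm|+r|\partial_tf_\pm|\le Cr^{-3/2-j}. \tag{3.6}$$

Let $z^\tau(t,r)=\tau^{-1}\int_0^\tau z(t+s,r)\,ds$, so that $\partial_tz^\tau$ is a difference quotient. Uniformly in $\tau$,
$$D_+\partial_tz_+^\tau=M\partial_tz_-^\tau+O(r^{-5/2-j}),\qquad 2\partial_tz_-^\tau=D_+z_-^\tau+O(r^{-3/2-j}).$$
Therefore
$$D_+\bigl(\partial_tz_+^\tau-\tfrac12Mz_-^\tau\bigr)=O(r^{-5/2-j}).$$
For fixed $\tau$, the bracket tends to zero as $r\to\infty$. Integrating from infinity along outgoing rays gives $|\partial_tz_+^\tau|\le Cr^{-3/2-j}$. The argument for $z_-$ is symmetric. Letting $\tau\to0$ completes the induction. The bound on $\partial_rw$ follows from (3.1). ∎

**Lemma 3.5.** *There is $\epsilon_1>0$ such that every limit from Lemma 3.4 with $e\le\epsilon_1$ on $\mathbb R\times[1,\infty)$ is independent of $t$. If in addition $q(0+)=0$, then $w=0$.*

*Proof. Step 1: the limit is static for $r\ge1$.* The hypothesis and the bound on $\partial_rw$ give $|w|\le\eta r^{-1/2}$ for $r\ge1$, where $\eta=C\epsilon_1^{1/3}$. Fix an integer $j\ge2\|\Gamma\|$ and let
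$$\Lambda=\sup_{t\in\mathbb R,\ r\ge1}r^{j+1/2}\max\bigl(|\partial_t^ju|,|\partial_t^jv|\bigr)<\infty.$$
The Landau–Kolmogorov interpolation inequality in $t$ gives
$$|\partial_t^lw|\le C\eta^{1-l/j}\Lambda^{l/j}r^{-1/2-l}\qquad(0\le l\le j,\ r\ge1).$$

By (3.2), $q(t,r)\le q(t',r+|t-t'|)$. So $q_\infty=\lim_{r\to\infty}q(t,r)$ does not depend on $t$, and

$$V=\frac{q_\infty}r-\int_r^\infty\Bigl(\frac1r-\frac1s\Bigr)|w(t,s)|^2\,ds. \tag{3.7}$$

It follows that $|\partial_t^lV|\le C\eta^{2-l/j}\Lambda^{l/j}r^{-1-l}$ for $1\le l\le j$ and $r\ge1$. The sources in (3.6) are thus bounded by $C\eta^2\Lambda r^{-3/2-j}$. Integrating (3.6) from infinity yields
$$\Lambda\le\frac{\|\Gamma\|+C\eta^2}{j+1/2}\,\Lambda.$$
For small $\epsilon_1$ this forces $\Lambda=0$. By interpolation, $\partial_tw=0$ for $r\ge1$.

*Step 2: the limit is static everywhere.* Let $\omega(r)=\sup_t|\partial_tw(t,r)|$ and fix $r_0>0$. For $r_0\le r\le1$, (3.7) gives $|\partial_tV|\le C_{r_0}\int_r^1\omega$. Differentiate (3.1) in $t$ and integrate along rays from $r=1$. This gives $\omega(r)\le C_{r_0}\int_r^1\omega$, so $\omega=0$. Hence $w$, $V$ and $q$ are static.

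*Step 3: static limits without point charge vanish.* The static equation is
$$i\alpha_r\,rw'=(i\Gamma+rV)w,\qquad rV=q(r)+r\int_r^\infty\frac{|w|^2}s\,ds.$$
If $q(0+)=0$, then $rV\to0$ as $r\to0$, so $rw'=(K+o(1))w$. Since $|w|\le Cr^{-1/2}$, Lemma 2.1 in the variable $-\log r$ shows that $w\to0$ as $r\to0$.

The real function $H=\langle w,(i\Gamma+rV)w\rangle$ therefore tends to zero at both $0$ and $\infty$. By the static equation,
$$H'=(rV)'|w|^2=|w|^2\int_r^\infty\frac{|w|^2}s\,ds\ \ge0.$$
So $H'\equiv0$, which forces $w=0$. ∎

### 3.4. Descent in the charge

Let $\mathcal Q$ be the set of constants $c>0$ such that $q_n\to c$ locally uniformly for some admissible sequence.

**Lemma 3.6.** *The set $\mathcal Q$ is empty.*

*Proof.* Suppose not. Put $\epsilon=\min(\epsilon_0,\epsilon_1)$. Choose $c\in\mathcal Q$ with $c<\inf\mathcal Q+\epsilon$, and a corresponding sequence. Consider the compact sets
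$$S_n=\{(t,r):|t|\le2,\ 0<r\le1,\ q_n(t,2r)-q_n(t,r)\ge\epsilon\}.$$

For large $n$, the set $S_n$ contains a point with time coordinate $s_n\in[-1,0]$. Otherwise Lemma 3.3 would give $q_n(0,r)\le Cr$ along a subsequence, contradicting $q_n\to c$. Since $q_n\to c$, we also have $\delta_n:=(\max_{S_n}r)^{1/2}\to0$.

Let $(t_n',r_n')$ maximize $r-\delta_n|t-s_n|$ on $S_n$. The maximum is positive, so $|t_n'-s_n|\le\delta_n$. Moreover,
$$r\le r_n'+\delta_n|t-t_n'|\qquad\text{on }S_n.$$

The sequence $(t_n+\lambda_nt_n',\ \lambda_nr_n')$ is admissible. Any limit of it, as in Lemma 3.4, satisfies
$$q\le c,\qquad e(0,1)\ge\epsilon,\qquad e\le\epsilon\ \text{ on }\mathbb R\times[1,\infty).$$
By Lemma 3.5 this limit is static, and $c'=q(0+)$ is positive. Also $c'\le c-\epsilon$.

Finally, $q(\nu r)\to c'$ as $\nu\to0$. Multiplying the scales $\lambda_nr_n'$ by factors $\nu_n$ that tend to zero slowly enough shows that $c'\in\mathcal Q$. This contradicts $c'<\inf\mathcal Q$. ∎

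We return to the original solution. By Lemma 3.1 there are $\tau_n\to0$ such that $|q(\tau_nt,\tau_nr)-q_*|\le1/n$ for $-2\le t<0$ and $n^{-2}\le r\le1$. The admissible sequence $(-\tau_n,\tau_n/n)$ then has limit $q_*$. By Lemma 3.6, $q_*=0$.

Lemma 3.1 now provides $R\in(0,T/2)$ with $q(t,2R)\le\epsilon_0$ for $-2R\le t<0$. By Lemma 3.3, $q(t,r)\le Cr/R$ for $-R\le t<0$. Thus $|\nabla V|=q/r^2\le C_R/|x|$, and Hardy's inequality gives
$$\frac d{dt}\|\nabla\psi\|_{L^2}\le\bigl\||\nabla V|\psi\bigr\|_{L^2}\le C_R\|\nabla\psi\|_{L^2}.$$
The $H^1$ norm stays bounded. This proves global existence.

### 3.5. Decay when $m=0$

We use conformal inversion, in the spirit of [CC]. After scaling and translation, the data are given at $t=1$ and supported in $r\le1/4$. It suffices to treat $t\ge1$, where $\psi$ is supported in $t-r\ge3/4$.

The map $(\tilde t,\tilde x)=(-t,x)/(t^2-r^2)$ sends $\{t>r\}$ to a backward cone, and $\tilde t\pm\tilde r=-1/(t\pm r)$. Put
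$$\tilde u=(t-r)u,\qquad\tilde v=(t+r)v,\qquad\tilde q=q,$$
and push the connection forward. The covariant equations for $u,v$, the identities (3.2), and the form $r^{-2}dt\wedge dr$ are all preserved. So $\tilde\psi=(t^2-r^2)(t-\alpha\cdot x)\psi$ is the spinor of a smooth symmetric solution of (MD) in the backward cone. We change gauge so that $\tilde A=0$.

On $\tilde t=-1$, the spinor $\tilde\psi$ is supported in $\tilde r\le1/3$. Extend it by zero and apply the global existence result just proved. By uniqueness in cones, $\tilde\psi$ is bounded for $-1\le\tilde t<0$. Undoing the inversion gives
$$|\psi|\le C(t+r)^{-1}(t-r)^{-2}\qquad\text{where }t^2-r^2\ge t.$$
The rest of the support in $t\ge1$ is bounded. This completes the proof of Theorem 1. ∎

## 4. A self-similar solution

In this section $m=0$, $d\ge4$ and $N\ge8$. The last condition is automatic for $d\ge5$.

**Proposition 4.1.** *In the cone $|x|\le|t|$, $t<0$, the system (MD) has a solution*
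$$\psi=|t|^{-3/2}\Psi(x/|t|),\qquad V=|t|^{-1}\mathcal V(x/|t|),\qquad A=0,$$
*where $\Psi$ and $\mathcal V$ are smooth on the closed unit ball and $\Psi(0)\ne0$.*

### 4.1. Reduction to an ODE

We first find a unit vector $\chi\in\mathbb C^N$ with

$$\chi^*\alpha_k\chi=0,\qquad\chi^*\alpha_k\alpha_l\chi=\delta_{kl}\qquad(k\le d,\ l\le4). \tag{4.1}$$

The matrices $\alpha_1,\dots,\alpha_4$ generate a copy of $M_4(\mathbb C)$. So we may write $\mathbb C^N=\mathbb C^4\otimes\mathbb C^{N/4}$ with $\alpha_l=a_l\otimes I$ for $l\le4$. The Hermitian involution $a_0=a_1a_2a_3a_4$ anticommutes with $a_1,\dots,a_4$. Hence $\beta=a_0\otimes b_0$ and $\alpha_k=a_0\otimes b_k$ for $k>4$, where the $b$'s are anticommuting Hermitian involutions.

Let $\chi_1,\chi_2$ be an orthonormal basis of $\ker(a_0-I)$. Since $N\ge8$, there are orthonormal eigenvectors $e_1,e_2$ of $b_0$. Take
$$\chi=2^{-1/2}(\chi_1\otimes e_1+\chi_2\otimes e_2).$$
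Then (4.1) follows from three facts:

- each $a_l$, $1\le l\le4$, exchanges the eigenspaces of $a_0$;
- $\frac14\operatorname{tr}\bigl((I+a_0)a_ka_l\bigr)=\delta_{kl}$ for $1\le k,l\le4$;
- $e_i^*b_ke_i=0$ for $k>4$.

The solution will depend only on $t,x_1,\dots,x_4$. Write $(x_1,\dots,x_4)=r\omega$ with $\omega\in S^3$. Put $\kappa=3/2$ and $\xi=|t|/r\ge1$. For complex scalar functions $u(\xi),v(\xi)$ and a real function $W(\xi)$, set
$$\psi=\frac{(u+v)+(u-v)\,\alpha\cdot\omega}{\sqrt2\,r^{3/2}}\,\chi,\qquad V=\frac{W}{|t|},\qquad A=0.$$
Define
$$\varrho=|u|^2+|v|^2,\qquad\delta=|v|^2-|u|^2,\qquad\mu=\varrho-\xi\delta.$$
By (4.1), $|\psi|^2=r^{-3}\varrho$ and $\psi^*\alpha\psi=-r^{-3}\delta\,\omega$. In particular the current has no components beyond the fourth.

Consider the system

$$
(\xi+1)u'=\frac{iW}\xi u-\kappa v,\qquad(\xi-1)v'=-\frac{iW}\xi v-\kappa u,\qquad W'=\mu. \tag{4.2}
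$$

The first two equations are the Dirac equation, which here reads $D_+u=\kappa v/r$, $D_-v=-\kappa u/r$. They imply $\mu'=-\delta$. The third gives $E=r^{-2}\mu\,\omega$. Hence $\operatorname{div}E=r^{-3}(\mu-\xi\mu')=r^{-3}\varrho$ and $\partial_tE=r^{-3}\delta\,\omega$. So a solution of (4.2) solves (MD) away from $r=0$.

### 4.2. Solutions that are smooth at the light cone

For $p>0$ prescribe

$$W(1)=p,\qquad u(1)=\sqrt{\tfrac12\Bigl(p+\frac{\kappa^2}p\Bigr)},\qquad v(1)=\frac{i\kappa}p\,u(1). \tag{4.3}$$

Substitute $\xi=1+p^2h$ and $(u,v,W)=(p^{-1/2}\hat u,\ p^{-3/2}\hat v,\ p\hat W)$. The problem becomes

$$
\begin{gathered}
(\xi+1)\hat u_h=\frac{ip^3\hat W}\xi\hat u-\kappa p\hat v,\qquad h\hat v_h=-p\Bigl(\frac{i\hat W}\xi\hat v+\kappa\hat u\Bigr),\qquad \hat W_h=(\xi+1)|\hat u|^2-h|\hat v|^2,\\
\hat W(0)=1,\qquad\hat u(0)=\sqrt{(p^2+\kappa^2)/2},\qquad\hat v(0)=i\kappa\hat u(0).
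\end{gathered}
$$

This makes sense for all $p\ge0$. Let $y\in\mathbb R^5$ be the difference between the unknown and its initial value. The system is real analytic and has the Briot–Bouquet form
$$hy_h=Jy+O(|h|+|y|^2),$$
where $J$ has eigenvalues $0$ and $\pm ip$. None of these is a positive integer. So $h\partial_h-J$ has a bounded inverse on power series $\sum_{n\ge1}y_nh^n$ with norm $\sum|y_n|\eta^n$, uniformly in $\eta$. For small $\eta$, the contraction principle gives a unique analytic solution, depending continuously on $p\ge0$.

At $p=0$ the functions $\hat u,\hat v$ are constant and $\hat W_h=\kappa^2-\kappa^4h/2$. Since $\mu=p^{-1}\hat W_h$, continuous dependence shows that

$$\mu\text{ takes negative values when }p>0\text{ is small.} \tag{4.4}$$

Put $z=2\bar uv$ and $G=2W-\xi\mu$. Then $|z|^2=\varrho^2-\delta^2$, and (4.2) gives

$$
\begin{gathered}
(\xi^2-1)\varrho'=-2\kappa\xi\operatorname{Re}z,\qquad(\xi^2-1)\delta'=-2\kappa\operatorname{Re}z,\\
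(\xi^2-1)z'=-2iWz-2\kappa(\xi\varrho-\delta),\qquad G'=\varrho,\qquad(\mu/\xi)'=-\varrho/\xi^2.
\end{gathered}\tag{4.5}
$$

In particular

$$|\varrho'|\le\frac{3\xi}{\xi^2-1}\,\varrho. \tag{4.6}$$

So each solution extends to $[1,\infty)$, with $\varrho>0$ and with $\mu/\xi$ strictly decreasing.

By (4.5), the quantity $\mu^2+2W\delta-2\kappa\operatorname{Im}z$ is constant. At $\xi=1$ we have
$$\mu=p+\kappa^2/p,\qquad2\delta=(\kappa^2/p^2-1)\mu,\qquad\operatorname{Im}z=\kappa\mu/p,$$
so the constant is zero. This is the reason for the choice (4.3). We obtain the first integral

$$2\kappa\operatorname{Im}z=\mu^2+2W\delta=\mu\varrho+G\delta. \tag{4.7}$$

### 4.3. Shooting

Define the open sets
$$\mathcal A=\{p>0:\ \mu<0\text{ somewhere}\},\qquad\mathcal B=\{p>0:\ \mu>2\kappa\text{ and }\delta<0\text{ at some point}\}.$$

If $\delta=0$ at some point, then $\mu=\varrho$ there, and (4.7) gives $\mu\le2\kappa$. Since $\mu'=-\delta$, the conditions $\mu>2\kappa$, $\delta<0$ persist for all larger $\xi$ once they hold. So does the condition $\mu<0$. Hence $\mathcal A\cap\mathcal B=\emptyset$.

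By (4.4), $\mathcal A$ contains all small $p$. The values at $\xi=1$ show that $\mathcal B$ contains all $p>\kappa$. Let $(0,p_*)$ be the first component of $\mathcal A$. Then $p_*\le\kappa$ and $p_*\notin\mathcal A\cup\mathcal B$.

At $p=p_*$ we have $\mu>0$ everywhere, and $\mu'\le0$ wherever $\mu>2\kappa$. Since $\mu(1)\ge2\kappa$, it follows that $0<\mu\le\mu_1:=\mu(1)$. For $\xi\ge2$, (4.6) gives $|\varrho'|\le4\varrho/\xi$. Therefore

$$\mu(\xi)=\xi\int_\xi^\infty\frac{\varrho(s)}{s^2}\,ds\ \ge\ \frac{\varrho(\xi)}5\qquad(\xi\ge2,\ p=p_*). \tag{4.8}$$

**Lemma 4.2.** *At $p=p_*$, we have $G(\xi)/\xi\to0$ as $\xi\to\infty$.*

*Proof.* The function $G$ is increasing, and there is nothing to prove if it is bounded. Otherwise choose $\xi_0\ge2$ with $G(\xi_0)>2\mu_1$.

For $p<p_*$, the function $\mu$ has a unique zero $L(p)$. This zero is simple, so $L$ is continuous. Also $L(p)\to\infty$ as $p\uparrow p_*$. Choose $p_1<p_*$ so that $\mu(\xi_0)>0$ and $G(\xi_0)>2\kappa$ for all $p\in[p_1,p_*]$. Consider the contractible set
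$$\Omega=\{(p,\xi):\ p_1\le p\le p_*,\ \xi\ge\xi_0,\ \mu\ge0\}.$$

We claim that $z\ne0$ on $\Omega$. If $z=0$, then $|\delta|=\varrho$, and (4.7) gives $\mu\varrho+G\delta=0$. This forces $\delta<0$ and $\mu=G>2\kappa$. Then $p\in\mathcal B$, which is impossible for $p\le p_*$.

So there is a continuous argument $\theta=\arg z$ on $\Omega$. At $\xi=L(p)$ we have $\delta=\varrho/\xi>0$, hence $\operatorname{Im}z>0$ by (4.7). By continuity we may normalize $\theta$ so that
$$\theta(p,L(p))\in(0,\pi)\qquad\text{for all }p\in[p_1,p_*).$$

On $\Omega$ we have $W\ge p>0$. By (4.5), $\theta'=-2W/(\xi^2-1)<0$ whenever $\theta=0$. It follows that $\theta>0$ on all of $[\xi_0,L(p)]$. Letting $p\uparrow p_*$ gives
$$\theta(p_*,\xi)\ge0\qquad(\xi\ge\xi_0).$$

On the other hand, (4.5) and (4.7) yield
$$
\begin{aligned}
(\xi^2-1)|z|^2\theta'&=-(G+\xi\mu)(\varrho^2-\delta^2)+(\xi\varrho-\delta)(\mu\varrho+G\delta)\\
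&=-\mu\,(G\varrho+\mu\delta).
\end{aligned}
$$
At $p=p_*$ and for $\xi\ge\xi_0$, we have $G\ge2\mu$ and $|z|,|\delta|\le\varrho$. With (4.8) this gives
$$-\theta'\ge\frac{\mu G}{2\xi^2\varrho}\ge\frac G{10\,\xi^2}.$$
Since $\theta$ is bounded below, $G/\xi^2$ is integrable. As $G$ increases, $G(\xi)/\xi\le\int_\xi^\infty G(s)s^{-2}\,ds\to0$. ∎

### 4.4. Regularity at the center

Fix $p=p_*$. For $\xi\ge2$ we have $G(2\xi)-G(\xi)\ge\xi\varrho(\xi)/16$. So Lemma 4.2 gives $\varrho\to0$. Then $\mu\to0$ by (4.8), and $2W/\xi=G/\xi+\mu\to0$.

In the variable $\log\xi$, the pair $(u,v)$ is thus a bounded solution of a linear system whose matrix tends to $-\kappa\begin{pmatrix}0&1\\1&0\end{pmatrix}$. By Lemma 2.1 and (4.8),
$$\varrho+\mu\le C_\epsilon\,\xi^{-3+\epsilon}\qquad\text{for every }\epsilon>0.$$
In particular, $W$ is bounded.

Regard $\Psi$ and $\mathcal V$ as functions of $y\in\mathbb R^4$, where $|y|=1/\xi$. They are smooth for $0<|y|\le1$. We have $|\Psi|^2=\xi^3\varrho\le C_\epsilon|y|^{-\epsilon}$, and both $\mathcal V$ and $|\nabla\mathcal V|=\xi^2\mu$ are bounded. Hence the equations
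$$\bigl(\alpha\cdot\nabla+y\cdot\nabla+\tfrac32+i\mathcal V\bigr)\Psi=0,\qquad-\Delta\mathcal V=|\Psi|^2$$
hold across $y=0$ in the sense of distributions.

Both equations are elliptic for $|y|<1$, and $\Psi\in L^s$ for all $s<\infty$. By elliptic regularity, $\Psi$ and $\mathcal V$ are smooth.

Finally, $(\xi^2-1)^{3/2}\varrho$ is nondecreasing by (4.6), so $\Psi(0)\ne0$. This proves Proposition 4.1. ∎

## 5. Proof of Theorem 2

We add the mass by constructing a stable manifold for a rescaled time-step map. No symmetry is imposed.

**Step 1: the map.** In (2.1), prescribe the potential $V$ of Proposition 4.1, which is invariant under (1.1). Let $B$ be the unit ball in $\mathbb R^d$ and let $k>d/2+1$.

Given data on $B$ at $t=-1$, solve (2.1) in the cone until $t=-1/2$, and rescale by (1.1) with $\lambda=1/2$. Call the resulting data $\mathcal S(Z,m)$. The self-similar data $Z_*$ satisfy $\mathcal S(Z_*,0)=Z_*$. The nonlinearity in (2.1) is polynomial and contains no derivatives. So $\mathcal S$ is a smooth map from a neighborhood of $(Z_*,0)$ in $H^k(B)\times\mathbb R$ to $H^k(B)$.

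To handle the constraints, let $\mathcal G$ be a right inverse of the divergence that maps $H^j(B)$ to $H^{j+1}(B)$ for all $j\ge0$. For instance, extend with compact support and apply $\nabla\Delta^{-1}$. The diffeomorphism
$$\Theta(\psi,A,F,e)=(\psi,A,F,e+\mathcal G|\psi|^2)$$
maps the closed subspace
$$X^k=\{(\psi,A,F,e)\in H^k(B):\ F=dA,\ \operatorname{div}e=0\}$$
onto the set of data satisfying the constraints. Smooth elements are dense in $X^k$, by dilation and mollification.

With $Y_*=\Theta^{-1}Z_*$, define on $X^k$
$$\mathcal R(\phi,m)=\Theta^{-1}\mathcal S\bigl(\Theta(Y_*+\phi),m\bigr)-Y_*,\qquad\mathcal L=D_\phi\mathcal R(0,0).$$

**Step 2: the spectrum of $\mathcal L$.** The linearization of (2.1) has constant principal coefficients and smooth lower-order coefficients. Its energy estimate in the cone is
$$\|\nabla^k\phi(-\tfrac12)\|_{L^2(\frac12B)}\le C_0\|\nabla^k\phi(-1)\|_{L^2(B)}+C_k\|\phi(-1)\|_{H^{k-1}(B)},$$
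with $C_0$ independent of $k$. Rescaling multiplies the left side by at most $2^{d/2-k}$. The derivative $D\Theta(Y_*)$ and its inverse differ from the identity by operators that gain a derivative. Therefore
$$\|\mathcal L\phi\|_{H^k}\le C_12^{-k}\|\phi\|_{H^k}+C_k\|\phi\|_{H^{k-1}},$$
with $C_1$ independent of $k$.

We now use a standard quasi-compactness argument; compare [He]. By Rellich's theorem, the last term is at most $2^{-k}\|\phi\|_{H^k}$ on a closed subspace of finite codimension. So for all large $k$, the operator $\mathcal L$ is the sum of a finite-rank operator and an operator of norm at most $1/4$. Its spectrum outside the disk of radius $1/4$ then consists of isolated eigenvalues of finite multiplicity.

Fix such a $k$. Choose $\nu\in(1/2,1)$ so that the circle of radius $\nu$ misses the spectrum. Let $P$ be the finite-rank spectral projection for the exterior of this circle. For some $\nu_-<\nu<\nu_+$,

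$$\|\mathcal L^n(I-P)\|\le C\nu_-^n,\qquad\|\mathcal L^{-n}P\|\le C\nu_+^{-n}\qquad(n\ge0). \tag{5.1}$$

The range of $P$ consists of smooth functions. To see this, let $k'>k$. Move the circle slightly, without changing $P$, so that it also misses the spectrum on $X^{k'}$. The Cauchy integral for $I-P$ shows that $PX^{k'}\subset X^{k'}$. But $PX^{k'}$ is dense in the finite-dimensional space $PX^k$, and so equals it.

**Step 3: the stable manifold.** After $n$ rescalings the mass is $2^{-n}m$. We therefore seek a decaying sequence with $\phi_{n+1}=\mathcal R(\phi_n,2^{-n}m)$. Put $f_n=\mathcal R(\phi_n,2^{-n}m)-\mathcal L\phi_n$. Given $\zeta\in\ker P$, it suffices to solve
$$\phi_n=\mathcal L^n\zeta+\sum_{j<n}\mathcal L^{n-1-j}(I-P)f_j-\sum_{j\ge n}\mathcal L^{n-1-j}Pf_j.$$

We have $\|f_n\|\le C(\|\phi_n\|^2+2^{-n}m)$. On a ball of radius $\eta$, the Lipschitz constant of $f_n$ in $\phi_n$ is $O(\eta+m)$. By (5.1) and $\nu>1/2$, the right side is a contraction on a small ball in the norm $\sup_n\nu^{-n}\|\phi_n\|_{H^k}$, provided $\zeta$ and $m$ are small.

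The solution has $\phi_0=\zeta+\Phi(\zeta,m)$, where $\Phi$ takes values in $PX^k$ and is Lipschitz in $\zeta$. These data form a Lipschitz graph of finite codimension. Since $\phi_n\to0$, continuous dependence on each dyadic time interval gives
$$|t|^{3/2}\psi(t,|t|\,\cdot)\to\Psi\quad\text{in }H^k(B),$$
and hence uniformly.

For $\zeta=0$ the data are smooth on $\overline B$. By persistence of regularity, the solution is then smooth in the cone. This treats all small $m\ge0$ with $T=1$. The scaling (1.1) gives every mass.

**Step 4: data on $\mathbb R^d$.** Extend the smooth data $\psi,A$ from the closed ball to compactly supported smooth functions. On the ball, $e=E-\nabla\Delta^{-1}|\psi|^2$ is divergence free. By the Poincaré lemma, $e_j=\partial_k\omega_{jk}$ with $\omega$ smooth and antisymmetric. Extend $\omega$ with compact support, keeping it antisymmetric, and define on $\mathbb R^d$
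$$E_j=\partial_j\Delta^{-1}|\psi|^2+\partial_k\omega_{jk}.$$
Then $E\in H^\infty$ and $\operatorname{div}E=|\psi|^2$.

By uniqueness in cones, any smooth solution with these data agrees in the cone, up to gauge, with the solution from Step 3. That solution satisfies $|\psi(t,0)|\sim|\Psi(0)|\,|t|^{-3/2}$ as $t\uparrow0$. So no smooth solution extends to $t=0$. This proves Theorem 2. ∎

## References

[Bi] P. Bizoń, *Equivariant self-similar wave maps from Minkowski spacetime into 3-sphere*, Comm. Math. Phys. 215 (2000).

[CC] Y. Choquet-Bruhat, D. Christodoulou, *Existence of global solutions of the Yang–Mills, Higgs and spinor field equations in 3+1 dimensions*, Ann. Sci. École Norm. Sup. 14 (1981).

[Ch] J. Chadam, *Global solutions of the Cauchy problem for the (classical) coupled Maxwell–Dirac equations in one space dimension*, J. Funct. Anal. 13 (1973).

[CHL] Y. Cho, S. Hong, K. Lee, *Conditional large-data global well-posedness of Dirac equation with Hartree-type nonlinearity*, arXiv:2203.16938.

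[CHN] T. Candy, S. Herr, K. Nakanishi, *Global existence and scattering of large solutions of the cubic Dirac equation*, arXiv:2611.27672.

[CL] Y. Cho, K. Lee, *The global dynamics for the Maxwell–Dirac system*, arXiv:2406.18887.

[CT] D. Christodoulou, A. S. Tahvildar-Zadeh, *On the regularity of spherically symmetric wave maps*, Comm. Pure Appl. Math. 46 (1993).

[DFS] P. D'Ancona, D. Foschi, S. Selberg, *Null structure and almost optimal local well-posedness of the Maxwell–Dirac system*, Amer. J. Math. 132 (2010).

[DKM] T. Duyckaerts, C. Kenig, F. Merle, *Classification of the radial solutions of the focusing, energy-critical wave equation*, Camb. J. Math. 1 (2013).

[DS] P. D'Ancona, S. Selberg, *Global well-posedness of the Maxwell–Dirac system in two space dimensions*, J. Funct. Anal. 260 (2011).

[EGS] M. Esteban, V. Georgiev, E. Séré, *Stationary solutions of the Maxwell–Dirac and the Klein–Gordon–Dirac equations*, Calc. Var. PDE 4 (1996).

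[FL] J. Fröhlich, E. Lenzmann, *Dynamical collapse of white dwarfs in Hartree- and Hartree–Fock theory*, Comm. Math. Phys. 274 (2007).

[FST] M. Flato, J. Simon, E. Taflin, *Asymptotic completeness, global existence and the infrared problem for the Maxwell–Dirac equations*, Mem. Amer. Math. Soc. 127 (1997).

[FSY] F. Finster, J. Smoller, S.-T. Yau, *Particle-like solutions of the Einstein–Dirac–Maxwell equations*, Phys. Lett. A 259 (1999).

[Ge] V. Georgiev, *Small amplitude solutions of the Maxwell–Dirac equations*, Indiana Univ. Math. J. 40 (1991).

[GO] C. Gavrus, S.-J. Oh, *Global well-posedness of high dimensional Maxwell–Dirac for small critical data*, Mem. Amer. Math. Soc. 264 (2020).

[He] H. Hennion, *Sur un théorème spectral et son application aux noyaux lipchitziens*, Proc. Amer. Math. Soc. 118 (1993).

[HIS] S. Herr, M. Ifrim, M. Spitz, *Modified scattering for the three dimensional Maxwell–Dirac system*, Ann. PDE 12 (2026), article 14; arXiv:2406.02460.

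[KL] J. Krieger, J. Lührmann, *Concentration compactness for the critical Maxwell–Klein–Gordon equation*, Ann. PDE 1 (2015).

[OT] S.-J. Oh, D. Tataru, *Global well-posedness and scattering of the (4+1)-dimensional Maxwell–Klein–Gordon equation*, Invent. Math. 205 (2016).

[St] M. Struwe, *Equivariant wave maps in two space dimensions*, Comm. Pure Appl. Math. 56 (2003).

[Th] B. Thaller, *The Dirac Equation*, Springer, 1992.
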